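\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}\newcommand{\bD}{\mathbf D}\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fG}{\mathfrak G}\newcommand{\fP}{\mathfrak P}\newcommand{\fL}{\mathfrak L}
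\newcommand{\fX}{\mathfrak X}\newcommand{\fq}{\mathfrak q}
\newcommand{\sA}{\mathsf A}\newcommand{\sL}{\mathsf L}
\newcommand{\ft}{{}^{\tau}\!}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\inn}{\mathrm{in}}\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\GL}{GL}

\title{Modularity of higher theta series with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng, Yun and Zhang constructed higher theta series on moduli stacks of Hermitian shtukas, and proved that they are modular in Chow groups up to torsion. We prove that the modularity relations hold in the \emph{integral} Chow group of the whole moduli stack. No prime is inverted, not even the characteristic $p$. The relations already hold for Fourier--Jacobi coefficients, and the method also gives a divisibility theorem of Ax--Katz type for special cycles. The proof pulls the relations back from smooth stacks of semilinear algebra, which parametrize what we call \emph{Gaussian data}, and shows that the Chow groups of these stacks have no $p$-torsion.
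\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a function field, a theta series is a finite character sum. Its transformation law, due to Weil \cite{We64}, is at bottom a statement about integers: it compares the numbers of solutions of two quadratic equations over a finite field.

In the \emph{higher theta series} of Feng, Yun and Zhang \cite{FYZ2}, which are modelled on Kudla's arithmetic theta series, these numbers are replaced by algebraic cycles on moduli stacks of Hermitian shtukas. The Modularity Conjecture for these series was established in three stages: in the $\ell$-adic cohomology of the generic fiber \cite{FYZ3}, in the Chow group of the generic fiber by Feng and Khan \cite{FK}, and finally on the whole moduli stack \cite{FYZ4}.

The conjecture is formulated with coefficients in a field of characteristic zero. However, the special cycles have natural classes in the integral Chow group, which for a stack of shtukas contains a great deal of torsion. In this paper we show that the transformation law holds for these integral classes.

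\subsection{Formulation of the results}\label{ss:results}

Let $X$ be a smooth, projective, geometrically connected curve over $k=\F_q$, of characteristic $p>2$. Let $\nu\colon X'\to X$ be an \'etale double cover, possibly split, with involution $\sigma$ and quadratic character $\eta$. Fix a line bundle $\fL$ on $X$ and integers $m,n,r\ge1$. We do not assume $m\le n$. The following objects are those of \cite{FYZ2}; see also \S\ref{ss:setup}.
\begin{itemize}
\item $\Sht=\Sht^r_{U(n),\fL}$ is the stack of Hermitian shtukas of rank $n$ with $r$ legs and similitude line bundle $\fL$. It is a smooth Deligne--Mumford stack of dimension $nr$.
\item For a vector bundle $\cE$ on $X'$, $\zeta\colon\cZ_\cE=\coprod_a\cZ_\cE(a)\to\Sht$ is the derived special cycle, decomposed according to the induced Hermitian form $a$ on $\cE$. It is quasi-smooth, so it has a fundamental class with integer coefficients \cite{Kh}. Rationally this is the class used in \cite{FYZ2,FYZ3}.
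\item $\cG$ is a vector bundle of rank $2m$ on $X'$ with a perfect skew-Hermitian form valued in $\nu^*\fL$. A Lagrangian sub-bundle $\cE\subset\cG$ has rank $m$ and an extension class $e_{\cG,\cE}$, which pairs with the forms $a$ by Serre duality.
\end{itemize}
We write $\CH$ for Chow groups with \emph{integer} coefficients. For a stack that is only locally of finite type, we take the inverse limit over quasi-compact open substacks. For $c\in k$, put
\begin{equation}\label{eq:Zc}
Z^c_\cE=\sum_{a\,:\,\langle e_{\cG,\cE},a\rangle=c}\zeta_*[\cZ_\cE(a)]\ \in\ \CH^{mr}(\Sht).
\end{equation}
Let $\psi_0$ be a nontrivial character of $k$, and $\chi$ a character of $\mathrm{Pic}_{X'}(k)$ with $\chi\circ\nu^*=\eta^n$. Up to a factor independent of $\cE$, the higher theta series is
\begin{equation}\label{eq:theta}
\wt Z^r_m(\cG,\cE)=\chi(\det\cE)\,q^{n\deg\cE/2}\sum_{c\in k}\psi_0(c)\,Z^c_\cE .
\end{equation}
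The Modularity Conjecture says that this does not depend on $\cE$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\cE_1,\cE_2\subset\cG$ be Lagrangian sub-bundles with $\deg\cE_1\le\deg\cE_2$. Then $\epsilon=\chi(\det\cE_2)/\chi(\det\cE_1)$ is $\pm1$, the number $h=n(\deg\cE_2-\deg\cE_1)/2$ is an integer, and for every $c\in k$
\begin{equation}\label{eq:main}
Z^c_{\cE_1}-Z^0_{\cE_1}=\epsilon\,q^{h}\,\bigl(Z^c_{\cE_2}-Z^0_{\cE_2}\bigr)
\end{equation}
in the integral Chow group $\CH^{mr}(\Sht)$.
\end{thm}

Multiplying \eqref{eq:main} by $\psi_0(c)$ and summing over $c$ gives the Modularity Conjecture. The coefficient on the left of \eqref{eq:main} is $1$, so no common factor remains to be removed from the relation.

The relation already holds before it is pushed all the way down to $\Sht$. The next statement is the analogue of the modularity of Fourier--Jacobi coefficients.

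\begin{thm}\label{thm:FJ}
Let $\cI=\cE_1\cap\cE_2$. If $\zeta$ is replaced in \eqref{eq:Zc} by the restriction map $\cZ_{\cE_i}\to\cZ_\cI$, then \eqref{eq:main} holds in $\CH_{r(n-m)}(\cZ_\cI)$.
\end{thm}

A quadratic character sum in $\rho$ variables over $k$ is divisible by $q^{\lfloor\rho/2\rfloor}$; this is the quadratic case of the Ax--Katz theorem. The same is true for cycles.

\begin{thm}\label{thm:div}
Suppose that $\rho=n(m\deg\fL-\deg\cE)\ge0$. Then on every quasi-compact open substack of $\Sht$, the classes $Z^c_\cE-Z^0_\cE$ are divisible by $q^{\lfloor\rho/2\rfloor}$.
\end{thm}

\begin{remark}
For $m>n$ the classes in \eqref{eq:main} vanish rationally, for reasons of dimension. Integrally they never vanish when $c\neq0$ and $\Sht\ne\varnothing$. Indeed, the automorphism $-1$ of a shtuka gives a map from $B\mu_2$, over a finite field, to $\Sht$. On $B\mu_2$ the nonzero points of $\cZ_\cE$ form free orbits and contribute nothing. The zero section contributes the top Chern class of $mr$ copies of the sign character, which generates $\CH^{mr}(B\mu_2)=\Z/2$.
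\end{remark}

\subsection{Comparison to earlier work}

The closest earlier result is the proof of the Modularity Conjecture in \cite{FYZ4}, which gives \eqref{eq:main} with rational coefficients. That paper, like \cite{FYZ3,FK}, realizes special cycles as traces of cohomological correspondences and applies a derived Fourier transform. It also proves a ``supermodularity'' for general linear groups, which we do not consider. Our proof does not use these modularity theorems or the trace formalism. We do take from \cite[\S2]{FYZ3} the idea of an auxiliary transverse Lagrangian, the Hermitian torsion sheaf attached to a transverse pair, and the evaluation of its Gauss sum.

The main difficulty lies at the prime $p$, and it has two sources. First, Fourier analysis requires dividing by $q$. Second, comparing two Lagrangians through a third one gives \eqref{eq:main} only after multiplication by a large power of $q$.

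\subsection{New ingredients}

\subsubsection{Gaussian data}
We present a special cycle, together with the function $\langle e_{\cG,\cE},a\rangle$ on it, by finitely many vector bundles and maps between them. These data have smooth moduli stacks, and we prove all relations there.

\subsubsection{Gaussian integrals}
After inverting $p$, the class of a Gaussian datum is the integral of a compactly supported motivic class on an Artin--Schreier cover. The integral makes sense even when the locus of Frobenius-fixed points is not proper. This is why no condition on the legs is needed. The underlying vanishing statement is the familiar one behind the Fourier transform \cite{La87}; for Artin--Schreier motives see \cite{CHS,Zh}. The dependence of the integral on an orientation is like that of the square root Euler classes of \cite{EG95,OT}.

\subsubsection{Purity at $p$}
We show that the stacks of Gaussian data have no $p$-torsion in their Chow groups. We also show that the Gaussian integral in $u$ variables is divisible by the $u$th power of the quadratic Gauss sum. Together these facts remove all denominators. Chow rings of other Frobenius-twisted quotients were computed by Brokemper \cite{Br}, and our divisibility argument uses the injectivity lemma of Atiyah and Bott \cite{AB}.

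\subsection{Organization of the paper}

Part 1 makes no reference to curves or shtukas. Gaussian data are defined in \S\ref{s:data}, the theory with $p$ inverted is developed in \S\ref{s:int}, and denominators are removed in \S\ref{s:p}. In Part 2, \S\ref{s:models} attaches Gaussian data to special cycles, and \S\ref{s:proof} deduces the three theorems.

\subsection{Notation}

\subsubsection{Coefficients}
Let $\cR$ be the quotient of the group ring $\Z[k]$ by $\sum_c[c]$, and let $\psi\colon k\to\cR^\times$ be the tautological character. The $\psi(c)$ with $c\ne0$ form a $\Z$-basis of $\cR$, and
\begin{equation}\label{eq:basis}
\sum_{c}\psi(c)Z^c=\sum_{c\ne0}\psi(c)(Z^c-Z^0).
\end{equation}
The nontrivial characters of $k$ embed $\cR$ in a product of copies of $\mathbf C$. Hence $g=\sum_{x\in k}\psi(x^2)$ satisfies $g^2=\pm q$, and the Gauss sum of a nondegenerate quadratic space of dimension $v$ over $k$ is $\pm g^v$.

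\subsubsection{Bundles}
We write $\ft U$ for the pullback of $U$ by the $q$-Frobenius of the base, and $x\mapsto\ft x$ for the relative Frobenius $U\to\ft U$. The top Chern class is $e(U)$, so $e(\ft U)=q^{\rk U}e(U)$. An \emph{embedding} of vector bundles is a map that is injective on fibers. An \emph{affine bundle} is an iterated torsor under vector bundles.

A \emph{quadratic bundle} $W$ has a nondegenerate quadratic form $\fq$, with bilinear form $(x,y)=\fq(x+y)-\fq(x)-\fq(y)$. We write $W^-$ for $(W,-\fq)$, $H(A)=A\oplus A^*$ for a hyperbolic bundle, and $a^*\colon W\to U^*$ for the adjoint of $a\colon U\to W$. For Lagrangians in $W$ put $\sgn(\Lambda,\Lambda')=(-1)^{\dim\Lambda/(\Lambda\cap\Lambda')}$. This is $1$ exactly when they lie in the same one of the two families.

\subsubsection{Intersection theory}
Quasi-smooth maps have Gysin pullbacks on integral Chow groups. These extend Fulton's refined Gysin maps and are compatible with composition and derived base change \cite{Kh}. Chow groups and higher Chow groups of quotient stacks are computed on finite-dimensional approximations \cite{EG98}. If $\fX$ is a smooth quotient stack, $\CH^*(\fX)$ is its operational Chow ring \cite[Propositions 4 and 19]{EG98}. So an identity in $\CH^*(\fX)$ gives an identity of operators on $\CH_*(T)$, for every algebraic space $T\to\fX$ of finite type.

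\part{Generalities on Gaussian data}

\section{Links and Gaussian data}\label{s:data}

In this section we introduce linear-algebraic substitutes for Hecke correspondences and for special cycles. We work over an algebraic space $T$ of finite type over $k$, and products are taken over $T$.

\subsection{Links}

\begin{defn}
Let $U_0,U_1$ be vector bundles with functions $\Phi_0,\Phi_1$ of degree at most $2$. A \emph{link} from $(U_0,\Phi_0)$ to $(U_1,\Phi_1)$ is a quadratic bundle $W$ with an affine map
\[
s\colon U_0\times U_1\to W,\qquad s(x_0,x_1)=w+ax_0+bx_1,
\]
such that $b$ is an embedding and
\begin{equation}\label{eq:link}
\fq(s(x_0,x_1))=\Phi_0(x_0)-\Phi_1(x_1).
\end{equation}
A \emph{polarization} consists of sub-bundles $\Xi_j\subset U_j$ and a Lagrangian $\Lambda\subset W$ with the following two properties, where $\ol U_j=U_j/\Xi_j$ and $K=W/\Lambda=\Lambda^*$. We have $a\Xi_0+b\Xi_1\subset\Lambda$, and $b$ induces an embedding $\ol U_1\to K$.
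\end{defn}

Links have evident orthogonal sums. For quadratic bundles $V_0,V_1$, the identity map of $V_0\perp V_1^-$ is a link from $(V_0,\fq)$ to $(V_1,\fq)$, which we call \emph{tautological}.

For a polarized link, $s$ induces $\ol s\colon\ol U_0\times\ol U_1\to K$. By \eqref{eq:link}, the derivative of $\Phi_j$ along $\Xi_j$ is an affine map $\partial_j\colon\ol U_j\to\Xi_j^*$, and
\[
a^*\ol s(x_0,x_1)=\partial_0(x_0),\qquad -b^*\ol s(x_0,x_1)=\partial_1(x_1).
\]
Let $D_j$ and $D_{01}$ be the derived zero loci of $\partial_j$ and $\ol s$. These identities give the \emph{associated correspondence} $D_0\leftarrow D_{01}\to D_1$.

\begin{lemma}\label{l:compose}
Links from $(U_0,\Phi_0)$ to $(U_1,\Phi_1)$ and from $(U_1,\Phi_1)$ to $(U_2,\Phi_2)$ have a composite. Composition commutes with orthogonal sums and preserves tautological links. Polarizations with the same $\Xi_1$ induce a polarization of the composite, for which $D_{02}=D_{01}\times_{D_1}D_{12}$.
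\end{lemma}

\begin{proof}
Denote the links by $(W_1,s_1)$ and $(W_2,s_2)$. The map $(b_1,a_2)$ embeds $U_1$ as a sub-bundle $J\subset W_1\perp W_2$. Since $\fq(s_1)+\fq(s_2)$ does not depend on $x_1$, the bundle $J$ is isotropic and $(s_1,s_2)$ takes values in $J^\perp$. The composite is the induced map $U_0\times U_2\to W=J^\perp/J$. Its linear part on $U_2$ is an embedding because $b_1$ and $b_2$ are. The assertions on sums and tautological links are immediate.

In the polarized case, $J$ meets $\Lambda_1\oplus\Lambda_2$ in $\Xi_1$, and $\ol U_1\to K_1\oplus K_2$ is an embedding. So the image $\Lambda$ of $(\Lambda_1\oplus\Lambda_2)\cap J^\perp$ is a Lagrangian sub-bundle of $W$, and
\[
K=(K_1\times_{\Xi_1^*}K_2)/\ol U_1 .
\]
As before, $\ol U_2\to K$ is an embedding. Since $K_1\to\Xi_1^*$ is surjective, $D_{01}\times_{D_1}D_{12}$ is the derived zero locus of $\ol U_0\times\ol U_1\times\ol U_2\to K_1\times_{\Xi_1^*}K_2$. Dividing source and target by the free translation action of $\ol U_1$ identifies this with $D_{02}$.
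\end{proof}

The preimage $\Lambda'\subset J^\perp$ of $\Lambda$ meets $\Lambda_1\oplus\Lambda_2$ in $(\Lambda_1\oplus\Lambda_2)\cap J^\perp$. We record for later use that this gives
\begin{equation}\label{eq:redsign}
\sgn(\Lambda',\Lambda_1\oplus\Lambda_2)=(-1)^{\rk\ol U_1}.
\end{equation}

\subsection{Gaussian data}

\begin{defn}
A \emph{Gaussian datum} $\bD$ of type $(u,d)$ is a link from $(U,\Phi)$ to $(\ft U,\ft\Phi)$, with $\rk U=u$ and $\rk W=2(u+d)$. A \emph{polarization} $(\Xi,\Lambda)$ of $\bD$ is a polarization of the link with $\Xi_0=\Xi$ and $\Xi_1=\ft\Xi$. We put $\xi=\rk\Xi$.
\end{defn}

Setting $c=\Phi(0)$, a Gaussian datum is the same as a tuple $(U,W,a,b,w,c)$, with $b$ an embedding, such that
\begin{equation}\label{eq:datum}
\fq\circ b=-\ft(\fq\circ a),\qquad b^*a=0,\qquad b^*w=-\ft(a^*w),\qquad\fq(w)=c-c^q .
\end{equation}
For a quadratic bundle $V$, we write $\bD\oplus V$ for the sum of $\bD$ and the tautological link from $V$ to $\ft V$.

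Put $\phi(x)=s(x,\ft x)$, so that
\begin{equation}\label{eq:AS}
\fq(\phi(x))=\Phi(x)-\Phi(x)^q .
\end{equation}
The map $\phi\colon U\to W$ is finite: composing it with a local left inverse of $b$ gives $x\mapsto\ft x+(\text{an affine map})$. If $\bD$ is polarized, the induced map $\ol\phi\colon\ol U\to K$ is finite for the same reason. It takes values in
\[
P=\{x\in K: -b^*x=\ft(a^*x)\text{ in }\ft\Xi^*\},
\]
which is smooth over $T$ of relative dimension $u+d-\xi$, since $b^*$ is surjective.

Let $\pi\colon Z(\bD)\to T$ be the derived fiber of $\ol\phi\colon\ol U\to P$ over the zero section. It is finite and quasi-smooth of relative dimension $-d$. Derived zero loci commute with fiber products, so $Z(\bD)$ is the fixed locus of the associated correspondence:
\begin{equation}\label{eq:fix}
Z(\bD)=D_{01}\times_{D_0\times\ft D_0}D_0 ,
\end{equation}
where $D_0$ is mapped by the graph of Frobenius. By \eqref{eq:AS}, $\Phi$ induces a locally constant function $Z(\bD)\to k$. The \emph{theta class} of the polarized datum is the operator
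\[
\theta(\bD)=\pi_*\bigl(\psi(\Phi)\cdot\pi^!(-)\bigr)\colon\CH_*(T)\otimes\cR\to\CH_{*-d}(T)\otimes\cR .
\]

\begin{example}\label{ex:gauss}
Let $V$ be a quadratic space of dimension $v$ over a field, and let $C$ be the graph of an isometry $V\cong\ft V$. Then $(0,C)$ polarizes the tautological datum. The geometric points of the fixed locus form a nondegenerate quadratic space of dimension $v$ over $k$. The theta class is its Gauss sum, which we denote by $G(C)=\pm g^v$.
\end{example}

\subsection{Moduli stacks}
Fix the ranks. We consider three stacks:
\begin{itemize}
\item $\fG$ parametrizes a Gaussian datum $\bD$ with an arbitrary Lagrangian $\Lambda\subset W$;
\item $\fG^+$ parametrizes in addition a quadratic bundle $V$ of rank $v$ and a Lagrangian $\Lambda^+\subset W\perp V\perp\ft V^-$;
\item $\fP$ parametrizes polarized Gaussian data.
\end{itemize}

\begin{lemma}\label{l:smooth}
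These stacks are quotients of smooth quasi-projective schemes by linear groups. The map that forgets $(w,c)$ is smooth.
\end{lemma}

\begin{proof}
Trivialize $(U,\Xi)$ and $(W,\Lambda)$. Frobenius twists have zero derivative, and $b^*$ is surjective. So the linearizations of the four equations \eqref{eq:datum} can be solved in turn for the variations of $b$, $a$, $w$ and $c$. On $\fP$ the first two equations hold automatically on $\ft\Xi$ and on $\ft\Xi\times\Xi$. The remaining ones are solved in the same way, using a section of $b^*$ that maps $\ft\ol U^*$ into $\Lambda$. Finally, $\fG^+$ is a Lagrangian Grassmannian bundle over $\fG\times BO_v$.
\end{proof}

In particular, $\theta$ is given by a class in $\CH^d(\fP)\otimes\cR$.

\section{Gaussian integrals}\label{s:int}

In this section we invert $p$ and express $\theta$ as an integral that does not require a polarization. The base $T$ is now a smooth quasi-projective scheme.

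\subsection{A compactly supported class}

Let $\mathbb A\in\mathrm{SH}(k)$ represent motivic cohomology with coefficients in $\cR[1/p]$. For a map $f\colon Y\to B$ of smooth quasi-projective schemes and a closed subset $\iota\colon B_0\to B$, put
\[
H^i_{B_0}(Y/B)=\Hom_{\mathrm{SH}(B)}\bigl(\iota_*\mathbf 1,\ f_!\mathbb A_Y(i)[2i]\bigr).
\]
We omit $B_0$ if it equals $B$. The six operations \cite{CD} give the following mutually compatible maps: base change in $B$, pullback along proper $B$-maps, integration along smooth $B$-maps, external products, and $H^i_{B_0}(Y/B)\to H^i(Y/T)$ when $B$ is a $T$-scheme and $B_0$ is proper over $T$. We have $H^i_{B_0}(B/B)=\CH_{\dim B-i}(B_0)\otimes\cR[1/p]$. For a vector bundle $U$, integration is an isomorphism $H^{i+\rk U}(U/T)\to H^i(T/T)$. The class with integral $1$ is the Thom class, and its restriction to the zero section is $e(U)$.

For a quadratic bundle $W$, let
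\[
\wt W=\{(x,c)\in W\times\A^1:\fq(x)=c-c^q\}.
\]
A superscript $\psi$ denotes the direct summand on which pullback by $c\mapsto c+c_0$ is multiplication by $\psi(c_0)$, for all $c_0\in k$. Adding the coordinates $c$ defines a $k$-torsor $\varpi\colon\wt W_1\times\wt W_2\to\wt{W_1\perp W_2}$. For $\gamma_i\in H^*(\wt W_i/T)^\psi$ put $\gamma_1\gamma_2=q^{-1}\varpi_*(\gamma_1\boxtimes\gamma_2)$. Since $\gamma_1\boxtimes\gamma_2$ is invariant under the deck group,
\begin{equation}\label{eq:prod}
\varpi^*(\gamma_1\gamma_2)=\gamma_1\boxtimes\gamma_2 .
\end{equation}

\begin{lemma}\label{l:vanish}
Let $\Lambda\subset W$ be a Lagrangian, $K=W/\Lambda$, and let $W'$ be a quadratic bundle. Then both maps
\[
H^*_{0}(\wt{W\perp W'}/K)^\psi\to H^*(\wt{W\perp W'}/T)^\psi\to H^*(\Lambda\times\wt{W'}/T)^\psi
\]
are isomorphisms, where $0$ denotes the zero section of $K$.
\end{lemma}

\begin{proof}
Zariski-locally on $K\smallsetminus0$, the function $\fq$ is one of the affine coordinates on the fibers of $W\perp W'\to K$. So the cover is a product with $\A^1$, on which $k$ acts by translations. Translations act trivially on the $!$-pushforward along $\A^1$, and $\sum_c\psi(c)=0$. Hence the $\psi$-summand of the $!$-pushforward of $\mathbb A$ to $K$ is supported on the zero section. Both claims follow from this and base change.
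\end{proof}

For $W'=0$, restriction to $c=0$ identifies the last group with $H^*(\Lambda/T)$. We let $\gamma_\Lambda$ be the class, in either of the first two groups, that corresponds to the Thom class of $\Lambda$. By the lemma and \eqref{eq:prod}, multiplication by $\gamma_\Lambda$ is a bijection
\begin{equation}\label{eq:gen}
H^*(\wt{W'}/T)^\psi\xrightarrow{\ \sim\ }H^{*+\rk\Lambda}(\wt{W\perp W'}/T)^\psi ,
\end{equation}
and $\gamma_{\Lambda_1\oplus\Lambda_2}=\gamma_{\Lambda_1}\gamma_{\Lambda_2}$.

\begin{lemma}\label{l:sign}
For two Lagrangians in $W$ we have $\gamma_{\Lambda'}=\sgn(\Lambda,\Lambda')\gamma_\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:gen}, $\gamma_{\Lambda'}$ is $\gamma_\Lambda$ times a locally constant function, which we may compute at a closed point. There $(W,\Lambda,\Lambda')$ is a sum of hyperbolic planes, so it suffices to treat $(H(L),L,L^*)$ for a line bundle $L$. Take $L=\cO(1)$ on $\mathbf P^1$ and restrict to the zero section. The ratio is $e(L^*)/e(L)=-1$.
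\end{proof}

\subsection{The integral}

By \eqref{eq:AS}, a Gaussian datum gives a finite map $(\phi,\Phi)\colon U\to\wt W$.

\begin{defn}
The \emph{Gaussian integral} of $\bD$ with respect to a Lagrangian $\Lambda\subset W$ is
\[
\Theta(\bD,\Lambda)=\int_U(\phi,\Phi)^*\gamma_\Lambda\ \in\ \CH^d(T)\otimes\cR[1/p].
\]
\end{defn}

This commutes with base change, so it defines a class on $\fG$. If $w=0$, restriction to the zero section of $U$ gives
\begin{equation}\label{eq:euler}
\Theta(\bD,\Lambda)\,e(U)=\psi(c)\,e(\Lambda).
\end{equation}

\begin{prop}\label{p:polarized}
If $(\Xi,\Lambda)$ is a polarization, then $\Theta(\bD,\Lambda)=(-1)^{u+d-\xi}q^{\xi}\,\theta(\bD)$.
\end{prop}

\begin{proof}
Let $B\subset\wt W$ be the preimage of $P\subset K$, and $B_0=\Lambda\times k$ the preimage of the zero section. Both are smooth, and $B_0$ has codimension $u+d-\xi$ in $B$. By the equation defining $P$, the formula
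\[
\alpha\bigl((x,c),z\bigr)=\bigl(x+az+b\,\ft z,\ c+(x,az)\bigr)
\]
defines a map $\alpha\colon B\times\Xi\to\wt W$ over $K$. The induced map $B\times\Xi\to B\times_K\wt W$ is finite. Pull back $\gamma_\Lambda\in H_0^{u+d}(\wt W/K)^\psi$ and integrate over $\Xi$. The result lies in $H^{u+d-\xi}_{B_0}(B/B)^\psi$, so it has the form
\[
\lambda\sum_{c\in k}\psi(c)\,[\Lambda\times\{c\}]
\]
for a locally constant function $\lambda$ on $T$.

After passing to an affine bundle over $T$, we may write $U=\ol U\oplus\Xi$. Then $(\phi,\Phi)\colon U\to\wt W$ is the composite of $(\phi,\Phi)\times\mathrm{id}\colon\ol U\times\Xi\to B\times\Xi$ with $\alpha$. The cycle $[B_0]$ is the flat pullback of the zero section of $P$, so its refined pullback to $\ol U$ is $[Z(\bD)]$. Integrating first over $\Xi$ and then over $\ol U$ gives $\Theta=\lambda\theta$.

The function $\lambda$ depends only on $(W,\Lambda,a|_\Xi,b|_{\ft\Xi})$, compatibly with base change. Here $a|_\Xi$ is an arbitrary map to $\Lambda$ and $b|_{\ft\Xi}$ is an arbitrary embedding. Such data form a smooth connected stack, so $\lambda$ depends only on the ranks. To compute it, take $U=\Xi$, $a=0$, $w=0$, $c=0$ and $\Lambda=\ft\Xi\oplus A$. Let $T$ be a product of projective lines, and $\Xi\oplus A$ the sum of the bundles $\cO(1)$ on the factors. Then $P=A^*$ and $\theta=e(A^*)$. So \eqref{eq:euler} reads $\lambda\,e(A^*)e(\Xi)=q^\xi e(\Xi)e(A)$, whence $\lambda=(-1)^{\rk\Lambda-\xi}q^\xi$.
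\end{proof}

\begin{prop}\label{p:stab}
There is a locally constant function $\varepsilon\colon\fG^+\to\{\pm1\}$, depending only on $(W,\Lambda,V,\Lambda^+)$, such that
\[
\Theta(\bD\oplus V,\Lambda^+)=\varepsilon\,g^v\,\Theta(\bD,\Lambda).
\]
At a geometric point, if $C$ is the graph of any isometry $V\cong\ft V$, then
\begin{equation}\label{eq:eps}
\varepsilon\,g^v=(-1)^v\sgn(\Lambda^+,\Lambda\oplus C)\,G(C).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:gen}, $\gamma_{\Lambda^+}=\gamma_\Lambda\gamma'$ for a unique class $\gamma'$ of degree $v$ attached to $V\perp\ft V^-$. By \eqref{eq:prod}, $\Theta(\bD\oplus V,\Lambda^+)$ is the product of $\Theta(\bD,\Lambda)$ with the integral over $V$ of the pullback of $\gamma'$. This last integral has degree $0$, so it is a locally constant function. We evaluate it at a point with values in a finite field over which $C$ is defined. There $\gamma'=\sgn(\Lambda^+,\Lambda\oplus C)\gamma_C$ by Lemma \ref{l:sign}. Proposition \ref{p:polarized} and Example \ref{ex:gauss} now give \eqref{eq:eps}.
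\end{proof}

\section{Removing the denominators}\label{s:p}

\subsection{Statement}
This section is devoted to the following integral form of the results of \S\ref{s:int}.

\begin{thm}\label{thm:integral}
Let $d\ge1$. There is a unique class $\Theta^\circ\in\CH^d(\fG)\otimes\cR$ with $\Theta=g^u\Theta^\circ$. The following identities hold with coefficients in $\cR$.
\begin{enumerate}
\item On $\fG^+$ we have $\Theta^\circ(\bD\oplus V,\Lambda^+)=\varepsilon\,\Theta^\circ(\bD,\Lambda)$.
\item Put $\kappa=(-1)^{u+d-\xi}q^{-\xi}g^u=\pm g^{u-2\xi}$. On $\fP$ we have $\theta=\kappa\,\Theta^\circ$ if $u\ge2\xi$, and $\kappa^{-1}\theta=\Theta^\circ$ if $u\le2\xi$.
\end{enumerate}
\end{thm}

Since $\cR$ is free over $\Z$, the theorem follows from Propositions \ref{p:polarized} and \ref{p:stab} and the next two statements.

\begin{prop}\label{p:torsion}
The Chow groups of $\fG$, $\fG^+$ and $\fP$ have no $p$-torsion.
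\end{prop}

\begin{prop}\label{p:divisible}
If $d\ge1$, then $g^{-u}\Theta$ lies in $\CH^d(\fG)\otimes\cR$.
\end{prop}

\subsection{Pure stacks}
Call a quotient stack $\fX$ \emph{pure} if its higher Chow groups $\CH_*(\fX,1;\Z/p)$ vanish.

\begin{lemma}\label{l:pure}\leavevmode
\begin{enumerate}
\item The Chow groups of a pure stack have no $p$-torsion.
\item A stack with a finite stratification by pure substacks is pure.
\item A smooth representable map whose fibers over all fields are affine spaces of a fixed dimension induces isomorphisms on higher Chow groups.
\item Let $G$ be a product of general linear groups and split orthogonal groups, with split maximal torus $\bT$. Pullback from $[Y/G]$ to $[Y/\bT]$ is injective on Chow groups and higher Chow groups with $\Z/p$-coefficients.
\item If a split torus $\bT$ acts on $\Gm^l$ through characters that are linearly independent modulo $p$, then $[\Gm^l/\bT]$ is pure. This includes $l=0$.
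\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the universal coefficient sequence, and (2) is the localization sequence \cite{Bl}. Part (3) reduces, by localization and noetherian induction, to homotopy invariance over a field.

The map in (4) is a tower of projective bundles, smooth quadric bundles (including double covers) and affine bundles. For the first two kinds, pulling back, multiplying by a power of the hyperplane class and pushing forward is multiplication by $1$ or $2$. This is injective since $p$ is odd.

In (5) the quotient is $BH$, where $H$ is the product of a split torus $\bT_1$ and a finite group of order prime to $p$. By transfer along $B\bT_1\to BH$ and the projective bundle formula, it suffices to treat $\operatorname{Spec}k$. This is pure because $k^\times$ has order prime to $p$.
\end{proof}

\subsection{The strata}\label{ss:strata}
We treat $\fG$ and $\fP$ together, setting $\Xi=0$ on $\fG$. Let $R\subset U$ be the radical of $\fq\circ a$, and let $R_0$ be the kernel of $U\to W/b(\ft U)$. Since $b^*a=0$, we have $R_0\subset R$. Stratify by requiring that the maps with kernels $R$, $R_0$, $\Xi\cap R$ and $\Xi\cap R_0$ have constant rank, in the scheme-theoretic sense.

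After passing to an affine bundle over a stratum, we have decompositions
\[
U=U_2\oplus R,\quad U_2=H(\Xi_2)\perp N,\quad R=R_1\oplus R_0,\quad R_i=\Xi_i\oplus\ol R_i,\quad\Xi=\Xi_2\oplus\Xi_1\oplus\Xi_0 .
\]
The maps $a$ and $b$ embed $U_2$ and $\ft U_2^-$ as orthogonal summands of $W$. In their complement, $b(\ft R)$ is isotropic. Modulo $b(\ft R)$, the map $a$ embeds $R_1$ as an isotropic sub-bundle of $b(\ft R)^\perp/b(\ft R)$. Choosing isotropic duals is again an affine bundle, and we obtain
\[
W=U_2\perp\ft U_2^-\perp H(\ft R)\perp M,\qquad M=H(R_1)\perp M_1,\qquad\rk M=2d .
\]
Here $b$ and $a|_{U_2}$ are the inclusions, and $a|_R$ is the projection to $R_1\subset M$ plus a linear map $a_1\colon R\to\ft R$.

Thus this affine bundle over the stratum is a quotient $[Y/G]$. The group $G$ is the product of $O(N)$, $O(M_1)$ and the general linear groups of the $\Xi_i$ and $\ol R_i$. We now regard all these as fixed split spaces over $k$, and $Y$ is the scheme of possible $(a_1,w,c,\Lambda)$. Let $\bT\subset G$ be the diagonal torus, and write $M_1=M_+\oplus M_-$ as a sum of $\bT$-stable Lagrangians.

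We first solve the equations for $(w,c)$. Write $w=(w_2,w_2',x,x^*,z,z^*,w_+,w_-)$ in the above decomposition, with $x\in\ft R$ and $z\in R_1$. Put
\[
\lambda=(\lambda_1,\lambda_0)=a^*w|_R=a_1^*x^*+z^*\in R_1^*\oplus R_0^*,\qquad\alpha=a_1|_{R_0}.
\]
The third equation of \eqref{eq:datum} says that $w_2'=\ft w_2$ and $x^*=-\ft\lambda$. Then $z^*=\lambda+a_1^*(\ft\lambda)$, and this must vanish on $R_0$. Replace $x$ by $a_1z-x$ and $c$ by $c-\fq(w_2)$. The equations that remain are
\begin{equation}\label{eq:A}
\lambda_0+\alpha^*(\ft\lambda)=0,\qquad\langle z,\lambda_1\rangle+\langle x,\ft\lambda\rangle+(w_-,w_+)=c-c^q .
\end{equation}
Let $\sA$ be the scheme of solutions $(\alpha,\lambda,x,z,w_\pm,c)$ of \eqref{eq:A} for which $\alpha(\Xi_0)\subset\ft(\Xi_1\oplus\Xi_0)$.

In the case of $\fG$, let $\sL$ be the Lagrangian Grassmannian of $W$. In the case of $\fP$, put $\ol M=H(\ol R_1)\perp M_1$, and let $\sL$ be the variety of Lagrangians in $N\perp\ft N^-\perp\ol M$ that meet $\ft N$ trivially.

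\begin{lemma}\label{l:Y}
$Y$ is a $\bT$-equivariant affine bundle over $\sA\times\sL$.
\end{lemma}

\begin{proof}
For $\fG$ the fiber coordinates are $w_2$ and $a_1|_{R_1}$.

For $\fP$, put $\ol R=\ol R_1\oplus\ol R_0$ and $W_1=N\perp\ft N^-\perp M$. Since $\Lambda$ contains $\Xi_2$ and $\ft\Xi$, it amounts to a Lagrangian in $W_1\perp H(\ft\ol R)$ that meets $\ft N\oplus\ft\ol R$ trivially. Its intersection with $W_1\oplus\ft\ol R$ is the graph of a linear map $\beta\colon\Lambda_1\to\ft\ol R$, where $\Lambda_1\subset W_1$ is a Lagrangian meeting $\ft N$ trivially. Every such pair $(\Lambda_1,\beta)$ occurs, and the corresponding $\Lambda$ form a torsor under $\wedge^2(\ft\ol R)$.

The remaining condition is $a(\Xi_1\oplus\Xi_0)\subset\Lambda$. It says that $\Xi_1\subset\Lambda_1$, and that the $\ft\ol R$-component of $a_1$ equals $\beta$ on $\Xi_1$ and $0$ on $\Xi_0$. So $\Lambda_1/\Xi_1$ is an arbitrary point of $\sL$, and $\alpha$ is subject exactly to the condition in the definition of $\sA$. The choices of $\beta$, $\Lambda$, $w_2$ and $a_1|_{R_1}$ form an affine bundle.
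\end{proof}

\begin{lemma}\label{l:A}
$\sA$ has a $\bT$-stable stratification in which each stratum has a smooth equivariant map, with affine spaces as fibers, to a representation of $\bT$, to $\Xi_0^*\smallsetminus0$, or to $\ol R_0^*\smallsetminus0$.
\end{lemma}

\begin{proof}
Write $\lambda_i=(\lambda_i',\lambda_i'')\in\Xi_i^*\oplus\ol R_i^*$, and let $\alpha',\alpha''$ be the restrictions of $\alpha$ to $\Xi_0,\ol R_0$. Then \eqref{eq:A} consists of three equations:
\[
\lambda_0'+\alpha'^*(\ft\lambda_1',\ft\lambda_0')=0,\qquad\lambda_0''+\alpha''^*(\ft\lambda)=0,\qquad\langle z,\lambda_1\rangle+\langle x,\ft\lambda\rangle+(w_-,w_+)=c-c^q .
\]
They are affine-linear in $\alpha'$, in $\alpha''$, and in $(x,z,w_-)$ respectively. Their linear parts are surjective when $(\lambda_1',\lambda_0')$, $\lambda$, and $(\lambda,w_+)$ respectively are nonzero. Consider
\[
\sA'=\{\lambda_1'=0,\ \lambda_0'\ne0\},\qquad\sA''=\{\lambda_1=0,\ \lambda_0'=0,\ \lambda_0''\ne0\},\qquad\sA_{c_0}=\{\lambda=0,\ w_+=0,\ c=c_0\},
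\]
for $c_0\in k^\times$. These are disjoint. They are closed, because $h=0$ is an open condition on the solutions of an \'etale equation $h+(\text{linear in }\ft h)=0$. By the above, $\sA'$ and $\sA''$ are affine bundles over $\Xi_0^*\smallsetminus0$ and $\ol R_0^*\smallsetminus0$, and each $\sA_{c_0}$ is a representation of $\bT$.

Let $\sA^\circ$ be their complement, and map it to $R_1^*\times M_+$ by $(\lambda_1,w_+)$. This map is smooth, because the Jacobian of \eqref{eq:A} with respect to $(\lambda_0,c)$ is invertible. On a fiber, the quantities $\lambda_1'$, $\lambda_1$ and $(\lambda_1,w_+)$ are constants. Take the three equations in turn. If the corresponding constant is nonzero, the equation eliminates some coordinates of $\alpha'$, $\alpha''$ or $(z,w_-)$. If it is zero, then on $\sA^\circ$ the equation is equivalent to $\lambda_0'=0$, $\lambda_0''=0$ or $c=0$. So every fiber is an affine space.
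\end{proof}

\begin{lemma}\label{l:L}
Let $\bT'\subset\bT$ be obtained by omitting some of the factors $\Gm$ that act on $R_0$. Then $[\sL/\bT']$ is pure.
\end{lemma}

\begin{proof}
For $\fG$, use the Schubert cells of $\sL$.

For $\fP$, put $W_2=N\perp\ol M$. A point of $\sL$ meets $W_2$ in an isotropic subspace $J$ of dimension $\frac12\dim\ol M$, and is the graph of an isometry $J^\perp/J\cong\ft N$. Let $l=\lfloor\frac12\dim N\rfloor$. Pulling back the standard maximal isotropic flag of $\ft N$ defines a map from $\sL$ to the variety of isotropic flags $J=J_0\subset J_1\subset\dots\subset J_l$ in $W_2$.

The torus $\bT'$ maps onto the diagonal torus of $O(W_2)$. Each Schubert cell of the flag variety is a simply transitive orbit of a split unipotent subgroup of $O(W_2)$ normalized by $\bT'$, and contains a $\bT'$-fixed flag. Since $O(W_2)$ acts on $\sL$, the preimage of the cell is equivariantly the product of the cell and the fiber over the fixed flag.

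That fiber consists of the flag-preserving isometries $J^\perp/J\cong\ft N$. Passing to associated graded spaces makes it an affine bundle over $\Gm^l$ if $\dim N$ is even, and over two copies of $\Gm^l$ if $\dim N$ is odd. The torus $\bT'$ acts on $\Gm^l$ by the characters $q\mu_i-\pi_i$. Here $\mu_i$ is the weight of the $i$th step of the standard flag of $N$, and $\pi_i$ is the weight of $J_i/J_{i-1}$. Up to sign the $\pi_i$ are distinct coordinate characters of $\bT'$. Hence the characters $q\mu_i-\pi_i$ are linearly independent modulo $p$, and Lemma \ref{l:pure}(5) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:torsion}]
Decompose $\Xi_0^*\smallsetminus0$ and $\ol R_0^*\smallsetminus0$ into $\bT$-orbits. The stabilizers are tori $\bT'$ as in Lemma \ref{l:L}. So Lemmas \ref{l:pure}--\ref{l:L} show that $[Y/\bT]$ is pure. By Lemma \ref{l:pure}, so are $[Y/G]$, the strata, and the stacks $\fG$ and $\fP$. For $\fG^+$ we argue as for $\fG$, with an extra factor $O(V)$ in $G$ and an extra Lagrangian Grassmannian in $\sL$.
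\end{proof}

\subsection{Divisibility}
We use the following observation of Atiyah and Bott \cite{AB}. Let $\fX_0\subset\fX$ be a closed embedding of smooth stacks, and suppose that the Euler class of the normal bundle is not a zero divisor in $\CH^*(\fX_0)/p$. Then
\begin{equation}\label{eq:AB}
\CH^*(\fX)/p\to\CH^*(\fX_0)/p\ \times\ \CH^*(\fX\smallsetminus\fX_0)/p
\end{equation}
is injective. This follows from the localization sequence and the self-intersection formula.

\begin{proof}[Proof of Proposition \ref{p:divisible}]
\emph{Step 1: normal bundles.} The strata of $\fG$ are smooth, by Lemma \ref{l:Y} and the smoothness of $\sA$. By Lemma \ref{l:smooth}, we may ignore $(w,c,\Lambda)$ in computing their normal spaces. Under a first-order deformation, the pair $(\ft U,\ft(\fq\circ a))$ stays constant. An isometric embedding into a nondegenerate space has no nontrivial first-order deformations. So we may keep $(W,b)$ fixed, and the deformation is given by an arbitrary map $\dot a\colon U\to b(\ft U)^\perp=U_2\oplus\ft R\oplus M$.

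It is tangent to the stratum exactly when two conditions hold: the induced map $R_0\to M/R_1$ vanishes, and the variation of $\fq\circ a$ vanishes on $R$. Given the first condition, the second is the vanishing of a quadratic form on $R/R_0$, and every such form occurs. So the normal bundle has graded pieces
\[
\Hom(R_0,M/R_1)\quad\text{and}\quad\Sym^2R_1^* .
\]
Put $i=\rk R_1\le d$. If $R_0\ne0$, the codimension is at least $2d-i+i(i+1)/2\ge2d>d$. We may therefore remove the closed substack where $R_0\ne0$ without changing $\CH^d$.

\emph{Step 2: restriction to fixed points.} Consider a stratum with $R=R_1$. For $c\in k$, the conditions $a_1=0$, $w=0$, $\Phi(0)=c$ define a map $[\sL/\bT]\to\fG$. We claim that the Chow ring of the stratum modulo $p$ injects into
\[
\prod_{c\in k}\CH^*([\sL/\bT])/p .
\]
By the Schubert decomposition, each factor is a free module over the polynomial ring $\CH^*(B\bT)/p$. In the proof of Lemma \ref{l:A}, the pieces $\sA'$ and $\sA''$ are now empty. The normal bundle of $\sA_{c_0}$ is $R^*\oplus M_+$, whose weights are nonzero modulo $p$. The fixed point with $c=c_0\ne0$ lies in $\sA_{c_0}$, and the one with $c=0$ lies in $\sA^\circ$. By Lemma \ref{l:pure}(3), restriction from each piece to its fixed point is an isomorphism on equivariant Chow groups, also after taking the product with $\sL$. The claim follows from \eqref{eq:AB} and Lemma \ref{l:pure}(4).

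The weights of the normal bundle $\Sym^2R^*$ of the stratum are also nonzero modulo $p$, as $p$ is odd. So its Euler class is not a zero divisor. Let $\Gamma$ be the product of the groups $\CH^d([\sL/\bT])$ over all $i$ and $c$; it is a free abelian group. Applying \eqref{eq:AB} to the strata in turn, we find that $\CH^d(\fG)/p\to\Gamma/p$ is injective. Consequently an element of $\CH^d(\fG)[1/p]$ whose image lies in $\Gamma$ belongs to $\CH^d(\fG)$. The same holds after tensoring with $\cR$.

\emph{Step 3: the value at the fixed points.} Over $[\sL/\bT]$ the datum is $\bD_R\oplus N$, where $\bD_R$ has underlying bundles $R$ and $H(\ft R)\perp M$. Use the Lagrangian $\Lambda_R=\ft R\oplus R\oplus M_+$. Since $e(R)$ is not a zero divisor, \eqref{eq:euler} gives
\[
\Theta(\bD_R,\Lambda_R)=\psi(c)\,q^i\,e(R)\,e(M_+).
\]
By Proposition \ref{p:stab}, $\Theta$ restricts to $\pm g^{u-i}$ times this class. So $g^{-u}\Theta$ restricts to $\pm\psi(c)g^i\,e(R)e(M_+)$, which lies in $\Gamma\otimes\cR$.
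\end{proof}

\part{Modularity}

\section{Gaussian models for special cycles}\label{s:models}

In this section we show that the special cycles of different Lagrangians come from polarizations of data $\bD'\oplus V$, with one and the same $\bD'$.

\subsection{The setup}\label{ss:setup}

A point of $\Sht$ over $T$ consists of legs $x_1,\dots,x_r\in X'(T)$ and vector bundles $\cF_j$ of rank $n$ on $X'\times T$, for $j=0,\frac12,1,\dots,r$, with $\cF_r=\ft\cF_0$. For integral $j$, the bundle $\cF_j$ has a perfect Hermitian form with values in $\nu^*(\omega_X\otimes\fL)$. There are inclusions $\cF_{j-1}\hookleftarrow\cF_{j-1/2}\hookrightarrow\cF_j$, along which the two forms have the same restriction. Their cokernels are line bundles on the graphs of $x_j$ and $\sigma x_j$. These graphs are disjoint, so
\begin{equation}\label{eq:lagr}
\cF_{j-1/2}\ \text{ is a Lagrangian sub-bundle of }\ \cF_{j-1}\perp\cF_j^- .
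\end{equation}
For a vector bundle $\cA$ on $X'$, the stack $\cZ_\cA$ is the derived space of compatible $t_j\in\mathrm{RHom}(\cA,\cF_j)$ with $t_r=\ft t_0$; see \cite[\S5]{FYZ2} and \cite[\S\S9.1, 10.2]{FYZ3}. It is finite over $\Sht$, and $\Sht\to X'^r$ is smooth \cite[Proposition 7.5, Lemma 6.9]{FYZ1}. By Riemann--Roch, the Euler characteristic of $\cA^*\otimes\cF_j$ for integral $j$ is
\[
\rho(\cA)=n(\rk\cA\cdot\deg\fL-\deg\cA).
\]

Fix a quasi-compact open substack $S\subset\Sht$, an isotropic sub-bundle $\cI\subset\cG$ of rank $m-m'$ with $m'\ge1$, and a nonempty finite set of Lagrangians $\cE\supset\cI$. Put $d=rm'$.

\begin{lemma}\label{l:aux}
There is a Lagrangian $\cE'\supset\cI$ with the following properties. We have $\cE'\cap\cE=\cI$ for all the given $\cE$, and $H^1(X',(\cE'/\cI)^*\otimes\cF_j)=0$ for all $j$ and all geometric points of $S$.
\end{lemma}

\begin{proof}
Choose a divisor $D_0$ on $X'$ such that all the bundles $\cF_j\otimes\omega_{X'}^{-1}(D_0)$ are globally generated. By Serre duality, the vanishing holds if $H^0((\cE'/\cI)(D_0))=0$. So the generic fiber of $\cE'/\cI$ must avoid the nonzero elements of the \emph{finite} set $H^0((\cI^\perp/\cI)(D_0))$. The Lagrangians in the generic fiber of $\cI^\perp/\cI$ that are transverse to one $\cE/\cI$ form an affine space over the infinite field $k(X)$. We are imposing finitely many nonempty Zariski-open conditions on it, so a solution exists. Take its saturation.
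\end{proof}

Fix such an $\cE'$ and one of the $\cE$. Put $\cQ=\cI^\perp/(\cE+\cE')$, a torsion sheaf. It is the cokernel both of $\cE/\cI\to\cI^\perp/\cE'$ and of the conjugate transpose map $\cE'/\cI\to\cI^\perp/\cE$. So its divisor is $\sigma$-invariant, hence equal to $\nu^*D_\cE$ for a divisor $D_\cE$ on $X$. Taking determinants shows that
\begin{equation}\label{eq:det}
\det\cE\otimes\nu^*\cO(D_\cE)\ \text{ does not depend on }\cE .
\end{equation}

Let $T\to\cZ_\cI|_S$ be a map from an algebraic space of finite type, and put $\cH_j=\nu_*\mathcal Hom(\cG,\cF_j)$. The trace of the tensor product of the forms is an alternating pairing $\langle\,,\rangle$ on $\cH_j$ with values in $\omega_X$. It is perfect for integral $j$. Let
\[
\cL_j,\ \cL_j',\ \cN_j,\ \cN_j^\perp\ \subset\ \cH_j
\]
consist of the maps that vanish on $\cE$, $\cE'$, $\cI$, $\cI^\perp$ respectively. For integral $j$, the first two are Lagrangian and the last two are mutual annihilators. The map $T\to\cZ_\cI$ gives compatible sections $t_j$ of $\cH_j/\cN_j$. Let
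\[
\mathbb Y_j,\quad\mathbb V_j,\quad\mathbb D_j
\]
be the derived spaces of sections lifting $t_j$ of $\cH_j/\cL_j'$, $\cH_j/(\cL_j+\cL_j')$, $\cH_j/\cL_j$ respectively. Then $\cZ_\cE\times_{\cZ_\cI}T$ is the fixed locus of the chain
\begin{equation}\label{eq:chain}
\mathbb D_0\leftarrow\mathbb D_{1/2}\to\mathbb D_1\leftarrow\cdots\to\mathbb D_r=\ft\mathbb D_0 .
\end{equation}

Cohomology is taken relative to $T$ in what follows. By Lemma \ref{l:aux}, $\mathbb Y_j$ is a torsor under the vector bundle $Y_j=H^0(\cN_j/\cL_j')$. Its rank is $y=\rho(\cE'/\cI)$ for integral $j$, and $y-m'$ otherwise. The sheaf $\cN_j/(\cL_j+\cL_j')=\nu_*\mathcal Ext^1(\cQ,\cF_j)$ has finite support and is flat over $T$. So $\mathbb V_j$ is a torsor under its space of sections $V_j$, a vector bundle of rank $v=2n\deg D_\cE$. There is a natural affine map $f\colon\mathbb Y_j\to\mathbb V_j$.

By Serre duality and Lemma \ref{l:aux}, $H^0(\cL_j'/\cN_j^\perp)$ vanishes on fibers for integral $j$, and hence for all $j$. So $B_j=H^1(\cL_j'/\cN_j^\perp)$ is a vector bundle, equal to $Y_j^*$ for integral $j$. The exact sequence
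\[
0\to\cL_j'/\cN_j^\perp\to\cH_j/\cL_j\to\cH_j/(\cL_j+\cL_j')\to0
\]
identifies $\mathbb D_j$ with the derived zero locus of the boundary map $\delta_j\colon\mathbb V_j\to B_j$, compatibly with \eqref{eq:chain}. The same sequence, with $\cN_j$ in place of $\cH_j$, gives
\begin{equation}\label{eq:rho}
\rho(\cE/\cI)+\rho(\cE'/\cI)=v\ge0 .
\end{equation}
This last equality holds for any two Lagrangians with intersection $\cI$.

\subsection{A generating function}
We drop the index $j$ and work with points over an affine base. Let $\Sigma\subset X$ be a nonempty finite set containing the support of $D_\cE$, and let $\Res$ be the sum of the residues at $\Sigma$. For a section $t$ of a quotient of $\cH$, let $t^\inn$ and $t^\out$ denote lifts to $\cH$ on the formal neighborhood of $\Sigma$ and on $X\smallsetminus\Sigma$.

For a section $t$ of $\cH/\cL$ or of $\cH/\cL'$, put
\[
Q(t)=\tfrac12\Res\langle t^\inn,t^\out\rangle .
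\]
By isotropy and the residue theorem, this is independent of the lifts. If $t\colon\cE\to\cF$ is lifted using local retractions $\cG\to\cE$, then $t^\inn-t^\out$ is $t$ composed with a cocycle for $\pm e_{\cG,\cE}$. So $Q(t)$ is a universal nonzero constant times $\langle e_{\cG,\cE},a(t)\rangle$, where $a(t)$ is the form induced on $\cE$. We rescale the pairing on $\cH$ to make this constant $1$.

An element of $V$ is represented by a regular section of $\cN$ on the formal neighborhood of $\Sigma$. Write it as $l-l'$, with $l$ and $l'$ meromorphic sections of $\cL$ and $\cL'$, and put
\[
\fq(l-l')=-\tfrac12\Res\langle l,l'\rangle .
\]
Adding a regular section $l_1$ to $l$ changes $\langle l,l'\rangle$ by the regular form $-\langle l_1,l-l'\rangle$, and similarly for $l'$. So $\fq$ is a well-defined quadratic form on $V$. The pairing of two regular sections has no residue, so its bilinear form is
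\begin{equation}\label{eq:bil}
(l-l',z)=\Res\langle l,z\rangle=\Res\langle l',z\rangle .
\end{equation}
For integral $j$ this is nondegenerate. Indeed, if it vanishes for all $z$, then $l$ and $l'$ are regular modulo $\cN^\perp$, since $\cN/\cN^\perp$ is self-dual. For $\cI=0$ this is, up to a constant, the form of \cite[\S2.3]{FYZ3}.

\begin{lemma}\label{l:generating}
Let $j$ be integral. Define a function of degree at most $2$ on $\mathbb V\times\mathbb Y$ by
\[
\Phi(x,t')=Q(t')+\fq(x-ft').
\]
\begin{enumerate}
\item The derivative of $\Phi$ along $Y$ is $\delta(x)\in B=Y^*$. In particular, $\Phi$ is affine-linear in $t'$.
\item If $x$ is the image of a section $t$ of $\cH/\cL$, then $\Phi(x,t')=Q(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x^\inn-t'^\inn=l-l'$. Away from $\Sigma$ we have $\cL+\cL'=\cN$, so $t'^\out$ is also a lift of $x$. Thus $\delta(x)$ is represented by $t'^\inn-t'^\out-l'$.

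(1) Let $z\in Y$. Taking residues in $\langle t'^\inn-t'^\out,z^\inn-z^\out\rangle=0$ gives $\Res\langle t'^\inn,z^\out\rangle=\Res\langle z^\inn,t'^\out\rangle$. Hence the derivative of $Q$ in the direction $z$ is $\Res\langle t'^\inn-t'^\out,z^\inn\rangle$. By \eqref{eq:bil}, that of $\fq(x-ft')$ is $-\Res\langle l',z^\inn\rangle$. The sum is the Serre pairing of $\delta(x)$ with $z$.

(2) Away from $\Sigma$, the sections $t$ and $t'$ have a common lift $h=t^\out=t'^\out$. Take $x^\inn=t^\inn$, $l=t^\inn-h$ and $l'=t'^\inn-h$. Then $\Res\langle l,l'\rangle=-2Q(t)+2Q(t')$, as required.
\end{proof}

\subsection{The models}

\begin{prop}\label{p:model}
After replacing $T$ by an affine bundle, there is a Gaussian datum $\bD'$ of type $(y,d)$ with a Lagrangian $\Lambda$, all independent of $\cE$, such that the following holds. For each $\cE$, the datum $\bD_\cE=\bD'\oplus V_0$ has a polarization $(\Xi,\Lambda^+)$ with $\rk\Xi=y$, and there is an isomorphism of derived spaces
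\[
Z(\bD_\cE)\cong\cZ_\cE\times_{\cZ_\cI}T
\]
under which $\Phi$ is the function $\langle e_{\cG,\cE},a\rangle$.
\end{prop}

\begin{proof}
Choose origins in $\mathbb Y_j$ for integral $j<r$, and give $\mathbb Y_r$ the Frobenius twist of the origin of $\mathbb Y_0$. Use their images as origins of the $\mathbb V_j$. Then $f$ is linear. Fix an integer $1\le j\le r$, and put
\[
\mathbf Y=Y_{j-1}\oplus Y_j,\qquad K=\mathbf Y/Y_{j-1/2},\qquad\mathbf V=V_{j-1}\perp V_j^-,\qquad C=V_{j-1/2}.
\]
Then $K$ is a vector bundle of rank $y+m'$. By \eqref{eq:lagr}, $C$ is a Lagrangian sub-bundle of $\mathbf V$. We also write $f$ for the map $\mathbf Y\to\mathbf V$; it sends $Y_{j-1/2}$ into $C$.

\emph{Step 1: the link for $\cE'$.} Let $\beta\colon\mathbf Y\to K$ be the affine map whose linear part is the projection and whose zero locus is $\mathbb Y_{j-1/2}$. The function $Q_{j-1}-Q_j$ vanishes on this locus. So it equals $\langle\beta,\beta'\rangle$ for an affine map $\beta'\colon\mathbf Y\to K^*$. The choices of $\beta'$ form a torsor under $\wedge^2K^*$, and we pass to this torsor. Then $s'=(\beta,\beta')\colon\mathbf Y\to H(K)$ is a link from $(Y_{j-1},Q_{j-1})$ to $(Y_j,Q_j)$. It is polarized by $\Xi=0$ and the Lagrangian $K^*$; here $Y_j\to K$ is an embedding because $Y_{j-1/2}\to Y_{j-1}$ is. Let $(\bD',\Lambda)$ be the composite of these $r$ polarized links. It has type $(y,rm')$.

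\emph{Step 2: the link for $\cE$.} Put $U_j=V_j\oplus Y_j$, with the function $\Phi_j$ of Lemma \ref{l:generating}, and put $\Xi_j=Y_j$. The map
\[
s(x,t')=\bigl(s'(t'),\,x-ft'\bigr)\in W^+=H(K)\perp\mathbf V,\qquad x\in\mathbf V,\ t'\in\mathbf Y,
\]
is a link from $(U_{j-1},\Phi_{j-1})$ to $(U_j,\Phi_j)$. In the coordinates $(t',x-ft')$ it is the sum of $s'$ and a tautological link. By Lemma \ref{l:compose}, the composite of these $r$ links is $\bD'\oplus V_0$.

\emph{Step 3: the Lagrangian.} Let $\ell\colon\mathbf Y\to W^+$ be the linear part of $s$ in the variable $t'$. Its image is isotropic by Lemma \ref{l:generating}(1). For $x\in C$, the functional $f^*x$ vanishes on $Y_{j-1/2}$, so it lies in $K^*$. Define an embedding
\[
\ell'\colon C\to K^*\oplus\mathbf V\subset W^+,\qquad\ell'(x)=(f^*x,x).
\]
Its image is isotropic and orthogonal to $\ell(\mathbf Y)$. For $z\in Y_{j-1/2}$, the vector $\ell(z)+\ell'(fz)$ lies in $K^*$ and is orthogonal to $\ell(\mathbf Y)$. Since $\ell(\mathbf Y)$ surjects onto $K$, this vector is zero. Therefore
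\[
\Lambda_j^+=\ell(\mathbf Y)+\ell'(C)
\]
is an extension of $K$ by $C$, and is a Lagrangian sub-bundle of $W^+$.

\emph{Step 4: the correspondence.} Dually, there is an exact sequence $0\to K^*\to W^+/\Lambda_j^+\to C^*\to0$. The image of $\ol s(x)$ in $C^*=\mathbf V/C$ is $x-ft'$, for any local section $t'$ of $\mathbb Y_{j-1/2}$. This defines a smooth map $\mathbf V\to C^*$ with zero locus $\mathbb V_{j-1/2}$. So the derived zero locus of $\ol s$ is that of its restriction $\mathbb V_{j-1/2}\to K^*$.

The map $(a^*,-b^*)$ embeds $K^*$ in $Y_{j-1}^*\oplus Y_j^*$, as the pairs of functionals that agree on $Y_{j-1/2}$. By \eqref{eq:lagr} and Serre duality, this sub-bundle is $B_{j-1/2}\subset B_{j-1}\oplus B_j$. By Lemma \ref{l:generating}(1), we have $\partial_{j-1}=\delta_{j-1}$ and $\partial_j=\delta_j$. So the restriction of $\ol s$ is $\delta_{j-1/2}$, and the associated correspondence is $\mathbb D_{j-1}\leftarrow\mathbb D_{j-1/2}\to\mathbb D_j$.

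Finally we check that $V_j\to W^+/\Lambda_j^+$ is an embedding. By the above, its kernel at a geometric point consists of the sections of $\cN_{j-1/2}/\cL_{j-1/2}$ that vanish in $\cN_{j-1}/\cL_{j-1}$. So it is zero, and we have constructed a polarization.

Let $(\Xi,\Lambda^+)$ be the composite polarization. Lemma \ref{l:compose} and \eqref{eq:fix} identify $Z(\bD_\cE)$ with the fixed locus of \eqref{eq:chain}. The two functions agree by Lemma \ref{l:generating}(2).
\end{proof}

\section{Proof of the integral modularity theorem}\label{s:proof}

In this section we evaluate a sign and then combine Theorem \ref{thm:integral} with Proposition \ref{p:model}.

\subsection{The Gauss sum}

\begin{lemma}\label{l:gauss}
For the data $(\bD',\Lambda,V_0,\Lambda^+)$ of Proposition \ref{p:model},
\[
\varepsilon\,g^v=(-1)^{y+d}\,\eta(D_\cE)^n\,q^{n\deg D_\cE}.
\]
\end{lemma}

\begin{proof}
The tuple $(W,\Lambda,V_0,\Lambda^+)$ depends only on the shtuka and on the linear parts of the maps $\beta'$. So $\varepsilon$ is pulled back from an affine bundle over $S$. Since $S\to X'^r$ is smooth, we may compute it at a geometric point whose legs avoid $\Sigma$. There each $C_j=V_{j-1/2}$ is the graph of an isometry. Let $C$ be the graph of the composite isometry $V_0\cong\ft V_0$. We apply \eqref{eq:eps}, noting that $v$ is even.

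The $j$th link now has a second polarization, given by $\Xi=0$ and $K^*\oplus C_j$. The composite of these is $\Lambda\oplus C$. The intersection of $K^*\oplus C_j$ with $\Lambda_j^+$ is $\ell'(C_j)$, so their relative sign is $(-1)^{y+m'}$. By \eqref{eq:redsign}, each of the $r-1$ compositions contributes $(-1)^v$ for the first polarization and $(-1)^{v+y}$ for the second. Hence
\[
\sgn(\Lambda^+,\Lambda\oplus C)=(-1)^{r(y+m')+(r-1)y}=(-1)^{y+d}.
\]

We evaluate $G(C)$ as in \cite[\S2.3]{FYZ3}. The fixed vectors form an $\cO_{X'}$-module of finite length, with the same local lengths as $\cQ^{\oplus n}$. The adjoint of multiplication by a function is multiplication by its conjugate. The part over a split place of $X$ is therefore hyperbolic, and its Gauss sum is the positive square root of its order. The part over an inert place is a Hermitian space over the residue field of $X'$, of dimension $n$ times the multiplicity of the place in $D_\cE$. Each dimension contributes an extra sign $-1$. So $G(C)=\eta(D_\cE)^nq^{v/2}$.
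\end{proof}

\subsection{Conclusion of the argument}

The stack $S$ is a quotient of an algebraic space by a general linear group, as one sees by choosing a basis of sections of a sufficiently positive twist of $\cF_0$. So the classical truncation of $\cZ_\cI|_S$ is such a quotient too. Let $T$ be a finite-dimensional approximation to it that computes $\CH_{r(n-m)}$. Passing to an affine bundle as in Proposition \ref{p:model} does not change this group.

Let $\pi\colon\cZ_\cE\to\cZ_\cI$ be the restriction map. It is finite and quasi-smooth by Proposition \ref{p:model}, and $[\cZ_\cE]=\pi^![\cZ_\cI]$. So the operator $\theta(\bD_\cE)$ sends the pullback of $[\cZ_\cI]$ to the class
\[
\vartheta_\cE=\sum_a\psi(\langle e_{\cG,\cE},a\rangle)\,\pi_*[\cZ_\cE(a)]\ \in\ \CH_{r(n-m)}(\cZ_\cI|_S)\otimes\cR .
\]
Let $\vartheta^\circ$ be the class in the same group obtained by applying $\Theta^\circ(\bD',\Lambda)$ instead. It does not depend on $\cE$.

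Apply Theorem \ref{thm:integral} to $\bD_\cE$, for which $u=v+y$ and $\xi=y$. By Lemma \ref{l:gauss} and \eqref{eq:rho}, the product $\kappa\varepsilon$ is
\begin{equation}\label{eq:kappa}
\kappa_\cE=(-g/q)^y\,\eta(D_\cE)^n\,q^{n\deg D_\cE}=\pm g^{\rho(\cE/\cI)} .
\end{equation}
We conclude that, with coefficients in $\cR$,
\begin{equation}\label{eq:key}
\vartheta_\cE=\kappa_\cE\,\vartheta^\circ\quad\text{if }\rho(\cE/\cI)\ge0,\qquad\qquad\kappa_\cE^{-1}\,\vartheta_\cE=\vartheta^\circ\quad\text{if }\rho(\cE/\cI)\le0 .
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:FJ}]
We may assume that $\cE_1\ne\cE_2$. Take $\cI=\cE_1\cap\cE_2$ and put $\rho_i=\rho(\cE_i/\cI)$. The hypothesis on degrees says that $\rho_1\ge\rho_2$. Applying \eqref{eq:rho} to the pair $(\cE_1,\cE_2)$ gives $\rho_1+\rho_2\ge0$. So $\rho_1\ge0$, and $\vartheta_{\cE_1}=\kappa_{\cE_1}\vartheta^\circ$. In either case of \eqref{eq:key} for $\cE_2$, it follows without any division that
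\[
\vartheta_{\cE_1}=(\kappa_{\cE_1}/\kappa_{\cE_2})\,\vartheta_{\cE_2},\qquad\kappa_{\cE_1}/\kappa_{\cE_2}\in\cR .
\]
By \eqref{eq:det}, $\det\cE_2\otimes(\det\cE_1)^{-1}\cong\nu^*\cO(D)$ with $D=D_{\cE_1}-D_{\cE_2}$. Hence $\epsilon=\eta(D)^n$ and $h=n\deg D$, and \eqref{eq:kappa} gives $\kappa_{\cE_1}/\kappa_{\cE_2}=\epsilon q^h$.

Comparing coefficients by means of \eqref{eq:basis} proves Theorem \ref{thm:FJ} over $S$, and $S$ was arbitrary. Pushing forward along the finite map $\cZ_\cI\to\Sht$ gives Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Take $\cI=0$. By \eqref{eq:key}, $\vartheta_\cE=\pm g^\rho\vartheta^\circ$. Since $g^2=\pm q$, this is divisible by $q^{\lfloor\rho/2\rfloor}$ in $\CH^{mr}(S)\otimes\cR$. Now use \eqref{eq:basis}.
\end{proof}

\end{document}
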